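\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\arccosh}{arccosh}
\def\D{\mathbb D}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\M{\mathcal M}
\def\Def{\mathcal D}
\def\An{\mathcal A}

\begin{document}
\title{\bf Sharp norm estimates for the Poincar\'e series operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the optimal rate in Kra's theta conjecture. Let $X$ be a hyperbolic surface of finite area with Euler characteristic $\chi$ and systole $\ell$. We show that the Poincar\'e series operator on integrable holomorphic $q$-differentials has norm at most $1-c_q(\min\{1,\ell\}/|\chi|)^{q-1}$, where $c_q>0$ is explicit and depends only on $q\ge2$. Examples show that this order is attained for every $\ell\le1$ and every topological type with a nontrivial moduli space. In particular, for quadratic differentials on closed surfaces of genus $g$ and systole at least $1$, the smallest possible gap between the norm and $1$ is of order $1/g$.
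\end{abstract}

\section{Introduction}

Poincar\'e series are the classical means of constructing automorphic forms. Let $\Pi:\D\to X=\D/\Gamma$ be the universal covering of a hyperbolic Riemann surface, and let $\rho|dz|$ denote the metric of curvature $-1$ on either surface. For an integer $q\ge2$, let $Q_q(X)$ be the space of holomorphic $q$-differentials $\phi=\phi(z)dz^q$ with
$$
\|\phi\|:=\int_X|\phi|\,\rho^{2-q}\,dx\,dy<\infty .
$$
The Poincar\'e series operator
$$
\Theta_q:Q_q(\D)\to Q_q(X),\qquad \Theta_q\psi=\sum_{\gamma\in\Gamma}(\psi\circ\gamma)\,(\gamma')^q,
$$
is surjective, and $\|\Theta_q\|\le1$ by the triangle inequality; see \cite{Kra72}. Kra's theta conjecture asserted that $\|\Theta_2\|<1$ when $X$ has finite area. McMullen \cite{McM89} proved this by showing that summation over the sheets of a covering of such a surface is a strict contraction exactly when the covering is nonamenable. In \cite{McM90} he used this contraction to solve the gluing problem in Thurston's hyperbolization of Haken manifolds. Surfaces of infinite area were studied by Ohtake \cite{Oht92}.
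\bigskip

From now on $X$ has genus $g$ and $n$ punctures, and $|\chi|=2g-2+n>0$. The systole $\ell(X)$ is the length of a shortest simple closed geodesic, with $\ell(X)=\infty$ for the thrice punctured sphere. McMullen's argument uses compactness and gives no numerical bound. Barrett and Diller found a second, effective proof.

\begin{theorem}[\cite{McM89,BD96}]\label{old}
If $\ell(X)\ge\ell>0$, then $\|\Theta_2\|\le1-c(g,n,\ell)$ for some $c(g,n,\ell)>0$.
\end{theorem}

Cremaschi and Dello Schiavo \cite{CD22} refined the argument of \cite{BD96} and gave an explicit formula for $c(g,n,\ell)$. The gap obtained there is superpolynomially small in $|\chi|$. These works leave open the true size of $1-\|\Theta_2\|$, and to our knowledge no lower bound polynomial in $|\chi|$ was known. We determine the optimal order in both parameters and for all weights.

\begin{theorem}\label{main}
For every hyperbolic Riemann surface $X$ of finite area and every integer $q\ge2$,
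$$
1-\|\Theta_q\|\ \ge\ \left(\frac{\min\{1,\ell(X)\}}{10^8\,q^4\,|\chi|}\right)^{q-1}.
$$
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}[label=(\roman*)]
\item Lemma \ref{collar} gives $1-\|\Theta_q\|\le2(\ell(X)/2)^{q-1}$ for every $X$. Hence, for fixed $g,n,q$ with $3g-3+n\ge1$, the gap $1-\|\Theta_q\|$ is comparable to $\ell(X)^{q-1}$ on the whole moduli space.

\item The adjoint of $\Theta_2$ is the derivative of the inclusion of the Teichm\"uller space of $X$ into the universal Teichm\"uller space \cite{McM89}. So Theorem \ref{main} gives the rate at which this inclusion contracts the Teichm\"uller metric.

\item The estimate in \cite{CD22} for the skinning map of an acylindrical $3$-manifold is deduced from a bound for $\|\Theta_2\|$ on the boundary components. Theorem \ref{main} can be used in place of that bound.

\item Theorem \ref{main} concerns the classical operator, that is, the universal covering. We make no claim about other nonamenable coverings, and the factor $10^8q^4$ has not been optimized.
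\end{enumerate}

Our second result shows that Theorem \ref{main} cannot be improved in either parameter.

\begin{theorem}\label{sharp}
Let $3g-3+n\ge1$ and $0<\ell\le1$. There is a surface $X$ of genus $g$ with $n$ punctures such that $\ell\le\ell(X)\le3\ell$ and, for all $q\ge2$,
$$
1-\|\Theta_q\|\ \le\ 2\left(\frac{100\,\ell}{|\chi|}\right)^{q-1}.
$$
\end{theorem}

Thus the infimum of $1-\|\Theta_q\|$ over the surfaces of type $(g,n)$ with systole at least $\ell$ is comparable to $(\ell/|\chi|)^{q-1}$, with constants depending only on $q$.
\bigskip

Our starting point is McMullen's observation that if $\|\Theta_q\psi\|$ is close to $\|\psi\|$, then the mass of $\psi$ is almost invariantly distributed among the sheets. We rule this out with a linear isoperimetric inequality. Its dual form, a bounded primitive of an area form, appears in \cite{BD96}. The gain comes from working in the flat metric of $\Theta_q\psi$ and measuring the variation of the mass only across the $O(q|\chi|)$ edges of its Delaunay decomposition. No lower bound for $|\Theta_q\psi|$ is then needed, so zeros of high order cost nothing.

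Section 2 collects the facts we need about the flat metric, and Section 3 proves the isoperimetric inequality. Theorem \ref{main} is proved in Section 4 and Theorem \ref{sharp} in Section 5.

\section{Flat metric and Delaunay decomposition}

Fix $\phi\in Q_q(X)$ with $\phi\not\equiv0$, and let $\overline X$ be $X$ with its punctures filled in. Let $Z\subset\overline X$ consist of the zeros of $\phi$ and all the punctures, and put $X'=\overline X\setminus Z$. The order $k_z$ of $\phi$ at a puncture is at least $1-q$, and $\sum_{z\in Z}k_z=q(2g-2)$. Hence
\begin{equation}\label{count}
1\le\#Z\le q(2g-2)+(q-1)n+n=q|\chi| .
\end{equation}

The metric $|\phi|^{1/q}|dz|$ is flat on $X'$ and has cone angle $\theta_z=2\pi(1+k_z/q)$ at $z\in Z$. In Sections 2--4, lengths $L(\cdot)$, areas $A(\cdot)$ and gradients refer to this metric or its lifts, unless stated otherwise. We write
$$
A=A(X),\qquad d(x)=\operatorname{dist}(x,Z),\qquad R=\max d,\qquad \ell_0=\min\{1,\ell(X)\}.
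$$
For $x\in X'$ there is a holomorphic local isometry $\iota_x$ from the Euclidean disc $D(0,d(x))$ into $X'$ with $\iota_x(0)=x$. It is unique up to rotation.

The first lemma is a version of the fact, used by Masur and Smillie \cite{MS91}, that a large flat disc forces a long cylinder.

\begin{lem}\label{radius}
$R^2\le\frac3{10}\,q^2A/\ell_0$.
\end{lem}

\begin{proof}
Take $x$ with $d(x)=R$, and put $\iota=\iota_x$, $r=R\sin(\pi/q)$ and $D=D(0,r)$. Since $\sin(\pi/q)\ge2/q$ and $4/\pi+\pi<4.8$, it suffices to show that
\begin{equation}\label{r}
4r^2\le\Big(\frac4\pi+\frac\pi{\ell(X)}\Big)A .
\end{equation}
This is clear if $\iota$ is injective on $D$.

Suppose that $\iota(u)=\iota(v)$ with $u\ne v$ in $D$. Then $\iota\circ T=\iota$ near $u$, where $T(w)=v+\omega(w-u)$ and $\omega^q=1$. The identity persists on the convex set $D(0,R)\cap T^{-1}D(0,R)$. If $\omega\ne1$, the fixed point $(v-\omega u)/(1-\omega)$ of $T$ lies in this set, which contradicts the local injectivity of $\iota$. So $T$ is the translation by $v-u$. We call $v-u$ a period.

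A number $a$ with $0<|a|<2r$ is a period exactly when $\iota(a/2)=\iota(-a/2)$. Therefore there is a period $a$ of least modulus, and after a rotation $a>0$. As $\iota$ is injective on $D(0,a/2)$, we have $a^2\le4A/\pi$.

Let $H=\sqrt{4r^2-a^2}$. The rectangle $-a/2\le\Real w<a/2$, $|\Imag w|<H/2$ lies in $D$. The restriction of $\iota$ to it extends to an $a$-periodic holomorphic map of the strip $|\Imag w|<H/2$. If two points of the rectangle had the same image, their difference would be a period, and it would be nonreal because $a$ is minimal. The map would then extend from the strip to a nonconstant holomorphic map $\C\to X$, which is impossible. So $X'$ contains an embedded flat cylinder of circumference $a$ and height $H$, and $aH\le A$.

The core of this cylinder is a simple closed flat geodesic. It cannot bound a disc with at most one puncture. Indeed, the sum of the numbers $2\pi-\theta_z$ over such a disc is less than $2\pi$, contrary to the Gauss--Bonnet theorem. So the core is homotopic to a simple closed hyperbolic geodesic of length $\lambda\ge\ell(X)$. The cylinder lifts to the corresponding annular cover, whose modulus is $\pi/\lambda$. Thus $H/a\le\pi/\ell(X)$ and $H^2\le\pi A/\ell(X)$. Since $4r^2=a^2+H^2$, we obtain \eqref{r}.
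\end{proof}

The following description holds for any closed flat surface with a nonempty finite set $Z$ containing all the cone points.

\begin{pro}[\cite{MS91,BS07}]\label{Del}
There is a finite cell decomposition of $\overline X$ with vertex set $Z$, the Delaunay decomposition, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each $2$-cell $P$ has a center $c_P\in X'$. It is the image under $\iota_{c_P}$, extended by continuity, of a convex polygon inscribed in the circle $|w|=d(c_P)$.
\item Develop the two cells adjacent to an edge $e$, with their discs, into the plane. The segment joining the two centers lies on the perpendicular bisector of $e$ and maps onto a segment $e^*\subset X'$. An interior point of $e^*$ has exactly two shortest paths to $Z$, and they develop onto the segments to the endpoints of $e$.
\item The union of the segments $e^*$ is the Voronoi graph, the set of points with more than one shortest path to $Z$.
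\end{enumerate}
\end{pro}

Every $2$-cell has at least three sides. By Euler's formula and \eqref{count}, the number of edges is at most
$$
3(\#Z+2g-2)\le3(q+1)|\chi|\le N:=5q|\chi| .
$$
Let $\nu$ be the measure on the Voronoi graph that equals $L(e)$ times arc length on each $e^*$. For a Borel function $v\ge0$ on $X'$, let $\M v(x)$ be the mean of $v\circ\iota_x$ over $D(0,d(x)/4)$.

\begin{lem}\label{nu}
We have
$$
\int d^{-2}\,d\nu\le2\pi N\qquad\text{and}\qquad\int\M v\,d\nu\le28\int_{X'}v\,dA .
$$
\end{lem}

\begin{proof}
On $e^*$ we have $d^2=s^2+L(e)^2/4$, where $s$ is the signed distance to the midpoint of $e$ in the developed picture. So each edge contributes at most $2\pi$ to the first integral.

Off the Voronoi graph $\Delta d^2=4$, and across $e^*$ the normal derivative of $d^2$ drops by $2L(e)$. Since $d^2$ is Lipschitz,
\begin{equation}\label{lap}
\Delta d^2=4\,dA-2\nu\qquad\text{on }X'
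\end{equation}
in the sense of distributions. Lift $d$, $\nu$ and $v$ to the universal cover $\widehat X$ of $X'$. There the ball $B(w,t)$ is a Euclidean disc for $t\le d(w)$. By \eqref{lap} and the bound $|\nabla d^2|\le2d$,
$$
2\nu(B(w,t))\le4\pi t^2+4\pi t\,(d(w)+t),\qquad t<d(w).
$$
In particular, $\nu(B(w,d(w)/3))\le\frac{10\pi}9d(w)^2$.

Let $\kappa(x,w)=16/(\pi d(x)^2)$ if $\operatorname{dist}(x,w)<d(x)/4$, and $\kappa(x,w)=0$ otherwise. Then $\M v(x)=\int_{\widehat X}\kappa(x,w)v(w)\,dA(w)$. If $\kappa(x,w)\ne0$, then $d(x)\ge\frac45d(w)$ and $x\in B(w,d(w)/3)$. Therefore
$$
\int_{\widehat X}\kappa(x,w)\,d\nu(x)\le\frac{16}\pi\cdot\frac{25}{16}\cdot\frac{10\pi}9<28 .
$$
The kernel $\kappa$ is invariant under the diagonal action of the deck group. So for a fundamental domain $F$, the integrals of $\kappa(x,w)v(w)\,d\nu(x)\,dA(w)$ over $F\times\widehat X$ and over $\widehat X\times F$ are equal. This gives the second inequality.
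\end{proof}

\section{Isoperimetric estimates}

In this section we show that the flat metric on $\D$ satisfies a linear isoperimetric inequality with constant
$$
\tau:=\sqrt{q+2}\;R .
$$
For $q=2$ and closed $X$, the related fact that this metric is Gromov hyperbolic at scale $R$ is due to Dankwart \cite{Dan10}. We use the classical inequality for inner parallel curves; see also \cite[Chapter 1]{BZ88}.

\begin{theorem}[\cite{Fia41,Har64}]\label{FH}
Let $D$ be a closed disc with smooth boundary and a smooth Riemannian metric of curvature $K\le0$. Let $t(\cdot)$ be the distance to $\partial D$, and let $\omega=-K\,dA$. For almost every $s\in(0,\max t)$,
$$
L(\{t=s\})\le L(\partial D)-\int_0^s\big(2\pi+\omega(\{t>u\})\big)\,du .
$$
\end{theorem}

\begin{lem}\label{iso}
The inequality $A(E)\le\tau L(\partial E)$ holds if $E\subset\D$ is a compact Jordan domain with piecewise smooth boundary. It also holds if $E$ is a finite union of lifts of Delaunay cells.
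\end{lem}

\begin{proof}
Consider first a Jordan domain $E$. After rounding the corners, we may assume that $\partial E$ is smooth. Write $\Pi^*\phi=\phi(z)dz^q$, fix $r>R$, and put $T=\sqrt{q+2}\,r$.

Apply Theorem \ref{FH} to the smooth metric $(|\phi|^2+\epsilon)^{1/q}|dz|^2$, whose quantities we mark with $\epsilon$. Here
$$
\omega_\epsilon=\frac1{2q}\Delta\log(|\phi|^2+\epsilon)\,dx\,dy\ge0 .
$$
Without the term $2\pi$, the inequality of Theorem \ref{FH} remains true for $s>\max t_\epsilon$, as one sees by letting $s\uparrow\max t_\epsilon$. Integration over $0<s<T$ gives
\begin{align*}
A_\epsilon(\{t_\epsilon\le T\})&\le TL_\epsilon(\partial E)-\int_0^T(T-u)\,\omega_\epsilon(\{t_\epsilon>u\})\,du\\
&\le TL_\epsilon(\partial E)-\frac{T^2-r^2}2\,\omega_\epsilon(\{t_\epsilon>T-r\}).
\end{align*}
As $\epsilon\downarrow0$, the function $t_\epsilon$ decreases to the flat distance $t$ to $\partial E$. The measures $\omega_\epsilon$ converge weakly to $\sum_z(2\pi k_z/q)\delta_z$, where $z$ runs over the zeros of $\phi$ in $\D$. Since the set $\{t>T-r\}$ is open, we get
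\begin{equation}\label{outer}
A(\{t<T\})+\frac{(q+1)r^2}2\sum_{t(z)>T-r}\frac{2\pi k_z}q\le TL(\partial E).
\end{equation}

Now let $y\in E$ with $t(y)\ge T$. A shortest path from $\Pi(y)$ to $Z$ is a straight segment of length less than $r$. Its lift starting at $y$ cannot leave the compact set $E$. So it ends at a zero $z$, and $t(z)>T-r$. The points reached in this way from a given $z$ have area at most $\theta_zr^2/2$. Since $k_z\ge1$, we have $\theta_z\le(q+1)2\pi k_z/q$. Thus the second term in \eqref{outer} is at least $A(\{t\ge T\})$, and $A(E)\le TL(\partial E)$. Let $r\downarrow R$.

If $E$ is a finite union of lifted cells, remove small sectors of radius $\epsilon$ at the vertices that are punctures. This changes the area and the perimeter by $O(\epsilon)$ and leaves a compact subset of $\D$. Its boundary is a finite graph whose vertices have even degree, so it splits into edge-disjoint Jordan curves. The domains they bound cover the set. Apply the first case to each of them and let $\epsilon\to0$.
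\end{proof}

Let $\sigma=|\phi|^{1/q}/\rho$ be the ratio of the flat metric to the hyperbolic one. Then $|\phi|\rho^{2-q}\,dx\,dy=\sigma^{q-2}dA$.

\begin{lem}\label{sigma}
On $X'$ we have $d/2\le\sigma\le2\tau$.
\end{lem}

\begin{proof}
The lower bound is the Schwarz lemma for $\iota_x$. For the upper bound we use the length--area method. Choose $\Pi$ so that $\Pi(0)=x$, and let $a(s)$ be the flat area of $\{|z|<s\}$. Lemma \ref{iso} and the Cauchy--Schwarz inequality give $a(s)^2\le2\pi\tau^2s\,a'(s)$. Integrating from $s$ to $1$, we find that $a(s)\le2\pi\tau^2/\log(1/s)$. By subharmonicity, $a(s)\ge\pi s^2|\phi(0)|^{2/q}=4\pi s^2\sigma(x)^2$. The choice $s^2=1/e$ yields $\sigma(x)^2\le e\tau^2$.
\end{proof}

\section{Norm estimates}

Let $\psi\in Q_q(\D)$, and assume that $\phi:=\Theta_q\psi\not\equiv0$. We apply the notation of the preceding sections to this $\phi$. The quotient $f=\psi/\Pi^*\phi$ is holomorphic on $\D':=\Pi^{-1}(X')$. For $x\in X'$,
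$$
\sum_{\Pi(y)=x}f(y)=1,\qquad S(x):=\sum_{\Pi(y)=x}|f(y)|\ge1 .
$$
Both series converge locally uniformly by the sub-mean value inequality. The quantity to be bounded from below is the deficit
\begin{equation}\label{deficit}
\Def:=\|\psi\|-\|\phi\|=\int_{X'}(S-1)\,\sigma^{q-2}\,dA .
\end{equation}

We first turn $|f|$ into a probability distribution on each fiber that varies slowly where $S$ is close to $1$.

\begin{lem}\label{partition}
There is a continuous function $p:\D'\to[0,1]$ with sum $1$ over each fiber of $\Pi$, such that for every straight segment $\alpha:[0,1]\to X'$,
$$
\sum_{\tilde\alpha}\big|p(\tilde\alpha(1))-p(\tilde\alpha(0))\big|\le100\int_\alpha\frac{\sqrt{\M(S-1)}}d\,ds .
$$
Here $\tilde\alpha$ runs over the lifts of $\alpha$ to $\D'$.
\end{lem}

\begin{proof}
We work in the coordinate of a disc $\iota_{x_0}$, with $x$ near its center. Let $f_j$ be the compositions of $f$ with the lifts of $\iota_{x_0}$. They are holomorphic, $\sum f_j=1$ and $\sum|f_j|=S$. Put $r=d(x)/4$ and
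$$
h(x,w)=\sqrt{\frac3\pi}\;\frac1r\Big(1-\frac{|w-x|^2}{r^2}\Big)_+,\qquad b_j(x)=\int|f_j(w)|\,h(x,w)^2\,dA(w).
$$
The $b_j$ do not depend on the coordinate, so they define a locally Lipschitz function $b$ on $\D'$. Since $\int h^2\,dA(w)=1$, the fiber sum $B=\sum b_j=\int Sh^2\,dA(w)$ is at least $1$. We take $p=b/(B\circ\Pi)$.

The kernel $h^2$ is radial about $x$. Hence the mean value property gives
$$
b_j(x)=f_j(x)+\int(|f_j|-f_j)\,h^2\,dA(w).
$$
Apply $\partial/\partial\bar x$, which annihilates $f_j(x)$. Since $b_j$ and $h$ are real, for almost every $x$ we get
$$
|\nabla b_j|=2\Big|\frac{\partial b_j}{\partial\bar x}\Big|\le\int\big||f_j|-f_j\big|\;2h\,|\nabla_xh|\,dA(w).
$$
Now $\big||f_j|-f_j\big|^2=2|f_j|(|f_j|-\Real f_j)$, so the Cauchy--Schwarz inequality shows that
$$
\sum_j\big||f_j|-f_j\big|\le\sqrt{2S(S-1)} .
$$
Because $|\nabla r|\le1/4$, we have $|\nabla_xh|\le\frac52\sqrt{3/\pi}\,r^{-2}$ for $|w-x|<r$. Therefore
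$$
\sum_j|\nabla b_j|\le2\sqrt{2B}\,\Big(\int(S-1)|\nabla_xh|^2\,dA(w)\Big)^{1/2}\le\frac{\sqrt{150\,B\,\M(S-1)}}r .
$$
Using $B\ge1$ and $r=d/4$, we conclude that
$$
\sum_j|\nabla(b_j/B)|\le\frac2B\sum_j|\nabla b_j|\le100\,\frac{\sqrt{\M(S-1)}}d
$$
almost everywhere. This proves the assertion for almost every small parallel translate of $\alpha$. The right side is continuous, so Fatou's lemma gives the assertion for $\alpha$ itself.
\end{proof}

Each lift $\widetilde P$ of a Delaunay cell $P$ comes with a lift of the disc $\iota_{c_P}$, and hence with a center $c_{\widetilde P}\in\D'$. Put $p_{\widetilde P}=p(c_{\widetilde P})$. The centers of the lifts of $P$ form the fiber over $c_P$, so
\begin{equation}\label{one}
\sum_{\widetilde P\text{ over }P}p_{\widetilde P}=1 .
\end{equation}
For a lifted edge $\tilde e$ with adjacent cells $\widetilde P$ and $\widetilde P'$, let $J(\tilde e)=|p_{\widetilde P}-p_{\widetilde P'}|$. Define the total variation
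$$
V=\sum_eL(e)\sum_{\tilde e\text{ over }e}J(\tilde e).
$$

\begin{theorem}[Key Estimate]\label{key}
For every $\delta>0$,
$$
\frac A\tau\ \le\ V\ \le\ 2N\delta+1400\,(6/\delta)^{(q-2)/2}\sqrt{N\Def}.
$$
\end{theorem}

\begin{proof}
For $s>0$, let $E_s$ be the union of the lifted cells with $p_{\widetilde P}>s$. It is a finite union by \eqref{one}. A lifted edge $\tilde e$ lies in $\partial E_s$ for a set of values $s$ of measure $J(\tilde e)$. By \eqref{one} and Lemma \ref{iso},
$$
A=\sum_{\widetilde P}p_{\widetilde P}A(\widetilde P)=\int_0^1A(E_s)\,ds\le\tau\int_0^1L(\partial E_s)\,ds=\tau V .
$$

For the upper bound, \eqref{one} gives $\sum_{\tilde e}J(\tilde e)\le2$ for each $e$. So the edges with $L(e)\le\delta$ contribute at most $2N\delta$ to $V$.

Let $L(e)>\delta$. The lifted discs of the two cells adjacent to $\tilde e$ agree near the interior of $\tilde e$, and hence on their whole overlap in the developed picture. Their centers are therefore joined by a lift of $e^*$. By equivariance, this matches the lifts of $e$ bijectively with those of $e^*$. Lemma \ref{partition} now gives
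$$
L(e)\sum_{\tilde e}J(\tilde e)\le100\int_{e^*}\frac{\sqrt{\M(S-1)}}d\,d\nu .
$$
For $x\in e^*$ we have $d(x)\ge L(e)/2>\delta/2$. On the disc defining $\M$ at $x$ we then have $d>3\delta/8$, and so $\sigma>\delta/6$ by Lemma \ref{sigma}. With $v=(S-1)\sigma^{q-2}$, it follows that
$$
\M(S-1)\le(6/\delta)^{q-2}\M v\qquad\text{on }e^* .
$$
By the Cauchy--Schwarz inequality, Lemma \ref{nu} and \eqref{deficit}, these edges contribute at most
$$
100\,(6/\delta)^{(q-2)/2}\Big(\int d^{-2}d\nu\Big)^{1/2}\Big(\int\M v\,d\nu\Big)^{1/2}\le100\,(6/\delta)^{(q-2)/2}\sqrt{56\pi N\Def}.
$$
Finally, $100\sqrt{56\pi}<1400$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We must show that $\|\psi\|\le(10^8q^4|\chi|/\ell_0)^{q-1}(\|\psi\|-\|\Theta_q\psi\|)$ for every $\psi$. This is trivial if $\Theta_q\psi=0$. Otherwise take $\delta=A/(4N\tau)$ in Theorem \ref{key}. Then $2N\delta=A/(2\tau)$, and after squaring we obtain
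$$
A\le8\cdot10^6\,\frac{N\tau^2}A\Big(\frac{24N\tau}A\Big)^{q-2}\Def .
$$
By Lemma \ref{sigma}, $\|\phi\|\le(2\tau)^{q-2}A$. Hence
$$
\|\phi\|\le8\cdot10^6\cdot48^{q-2}\Big(\frac{N\tau^2}A\Big)^{q-1}\Def .
$$
Since $N=5q|\chi|$ and $\tau^2\le2qR^2$, Lemma \ref{radius} gives $N\tau^2/A\le3q^4|\chi|/\ell_0$. Therefore
$$
\|\psi\|=\|\phi\|+\Def\le\big(24\cdot10^6\cdot144^{q-2}+1\big)\Big(\frac{q^4|\chi|}{\ell_0}\Big)^{q-1}\Def\le\Big(\frac{10^8q^4|\chi|}{\ell_0}\Big)^{q-1}\Def .\qedhere
$$
\end{proof}

\section{Sharpness of the norm estimates}

In this section lengths and distances are hyperbolic unless another metric is named.

\subsection{Wide collars}

It is known that wide collars force $\|\Theta_2\|$ to be close to $1$ \cite{McM89,Oht92}. We need a quantitative version, which we obtain by testing on the relative Poincar\'e series of the core geodesic.

\begin{lem}\label{collar}
If a simple closed geodesic of length $\lambda$ in $X$ has an embedded collar of half-width $W$, then
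$$
1-\|\Theta_q\|\le2(\cosh W)^{1-q}.
$$
In particular, $1-\|\Theta_q\|\le2\tanh^{q-1}(\lambda/2)$.
\end{lem}

\begin{proof}
Take the strip $\Sigma=\{0<\Imag\zeta<\pi\}$ as the universal cover, with $\rho=1/\sin(\Imag\zeta)$, so that the geodesic corresponds to $\zeta\mapsto\zeta+\lambda$. On the annulus $\Sigma/\lambda\Z$, the differential $d\zeta^q$ has norm
$$
I=\lambda\int_0^\pi\sin^{q-2}y\,dy .
$$
Let $\phi$ be its push-forward to $X$, and let $\psi_\epsilon=\lambda\epsilon\,e^{-\pi\epsilon^2\zeta^2}d\zeta^q$. As $\epsilon\to0$, we have $\|\psi_\epsilon\|\to I$. By Poisson summation, $\sum_{k\in\Z}\lambda\epsilon\,e^{-\pi\epsilon^2(\zeta+k\lambda)^2}\to1$ uniformly on $\Sigma$. Hence $\Theta_q\psi_\epsilon\to\phi$ in norm, and $\|\Theta_q\|\ge\|\phi\|/I$.

The collar is the injective image of $\{\beta<\Imag\zeta<\pi-\beta\}/\lambda\Z$, where $\sin\beta=1/\cosh W$. The mass of $d\zeta^q$ outside this subannulus is
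$$
I'=2\lambda\int_0^\beta\sin^{q-2}y\,dy\le I\sin^{q-1}\beta ,
$$
as the substitution $\sin y=u\sin\beta$ shows. Over the collar, one sheet carries mass $I-I'$, and the other sheets together carry at most $I'$. So $\|\phi\|\ge I-2I'$, which proves the first assertion. By the collar lemma \cite{Bus92}, one can always take $\cosh W=\coth(\lambda/2)$.
\end{proof}

\subsection{A sharp example}

To prove Theorem \ref{sharp}, we join two large cusps to form a collar that contains a fixed proportion of the area.

\begin{proof}[Proof of Theorem \ref{sharp}]
\emph{Step 1: two large cusps.} We first construct a triangulated closed surface, with one or two components, having $n$ ordinary vertices and two special vertices $v_\pm$. The numbers $m_\pm$ of corners at $v_\pm$ will satisfy
\begin{equation}\label{m}
m:=\min\{m_+,m_-\}\ge\max\{2,|\chi|/2\}.
\end{equation}
By a lune we mean a bigon with vertices $v_\pm$, divided into two triangles by an interior vertex joined to both.

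If $g=1$, then $n\ge1$, and we form a sphere from $n$ lunes. If $g\ge2$, identify opposite sides of a $(4g-2)$-gon. This gives a surface of genus $g-1$ with two vertices $v_\pm$, which alternate around the polygon. Cut the polygon into $2g-2$ quadrilaterals with alternating vertices, and cut each of these into two triangles. Then slit a side of the polygon open and insert $n$ lunes. In both cases there are $2|\chi|$ triangles, and each has a corner at $v_+$ and a corner at $v_-$.

If $g=0$, then $n\ge4$. Put $n_+=\lceil n/2\rceil$ and $n_-=\lfloor n/2\rfloor$. Take two spheres, the doubles of polygons with $n_\pm+1$ vertices triangulated by the diagonals from a vertex $v_\pm$. Then $m_\pm=2(n_\pm-1)$. So \eqref{m} holds in all cases.

Replace the triangles by ideal hyperbolic triangles glued without shear, and call the resulting surface $X_0$. Each component of $X_0$ is the quotient of the upper half-plane by a torsion-free subgroup of $\mathrm{PSL}_2(\Z)$. So its closed geodesics have length at least $2\arccosh(3/2)>1$. The cusp $v_\pm$ has width $m_\pm$. Placing it at $\infty$, we get a cusp coordinate $w_\pm=z/m_\pm\in\C/\Z$. The neighborhoods $C_\pm=\{\Imag w_\pm>1/m\}$ lie in the standard horodiscs $\{\Imag z>1\}$, so they are embedded and disjoint.
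\medskip

\emph{Step 2: gluing.} Let $H=\pi/\ell-2/m$. Since $m\ge2$ and $\ell\le1$,
\begin{equation}\label{H}
\frac{mH}2=\frac{\pi m}{2\ell}-1\ge\frac m\ell\ge2 .
\end{equation}
Remove the sets $\{\Imag w_\pm>H/2\}$ from $X_0$, and glue the two boundary circles by $w_++w_-=iH$. The result is a Riemann surface $X$ of genus $g$ with $n$ punctures. With $y=\Imag w_+$, it contains the annulus $\An=\{1/m<y<H-1/m\}$. The middle circle $\alpha=\{y=H/2\}$ is homotopic neither to a point nor to a puncture. The modulus of $\An$ is $\pi/\ell-4/m\ge(\pi-2)/\ell$. By the Schwarz lemma, $\alpha$ has length at most $\pi\ell/(\pi-2)\le3\ell$ in $X$.

Let $\rho_0$ be the metric that $X$ inherits from $X_0$. On $\An$ its density is $\max\{1/y,1/(H-y)\}$. Consider also the metric on $\An$ with density
$$
\rho_1=\frac\ell{\sin(\ell(y+1/m))}\ge\ell .
$$
It has curvature $-1$ and is symmetric under $y\mapsto H-y$. On $\partial\An$ we have $\rho_1=\ell/\sin(2\ell/m)<m=\rho_0$. So the metric equal to $\max\{\rho_0,\rho_1\}$ on $\An$ and to $\rho_0$ elsewhere is locally a maximum of metrics of curvature $-1$. By Ahlfors' lemma \cite{Ahl38}, it is at most the hyperbolic metric of $X$. In particular, by \eqref{H},
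\begin{equation}\label{dist}
\operatorname{dist}(\alpha,X\setminus\An)\ge\log(mH/2)\ge\log(m/\ell).
\end{equation}

\emph{Step 3: the systole.} Let $\gamma$ be a closed geodesic of $X$. If $\gamma\subset\An$, it winds around $\An$, and its length is at least $\ell$ because $\rho_1\ge\ell$. If $\gamma$ leaves $\An$ and meets $\alpha$, its length is at least $2\log2>1$ by \eqref{dist}.

Otherwise $\gamma$ is a loop in $X_0$ through a point outside $C_+\cup C_-$. In $X_0$ it is homotopic neither to a point nor into an ordinary cusp. If its holonomy is hyperbolic, its $\rho_0$-length exceeds $1$ by Step 1. If it is homotopic into $v_\pm$, it lifts to a path from a point $w_\pm$ with $\Imag w_\pm\le1/m$ to $w_\pm+k$, where $k$ is a nonzero integer. Its $\rho_0$-length is then at least $2\arcsinh(m/2)>1$. Hence $\ell\le\ell(X)\le3\ell$.
\medskip

\emph{Step 4: the collar.} Let $\lambda\ge\ell$ be the length of the geodesic homotopic to $\alpha$. Lift $\An$ homeomorphically to the corresponding annular cover of $X$. There, an essential loop through a point at distance $t$ from the core has length at least $2\arcsinh(\cosh t\,\sinh(\lambda/2))$. So every point of the lift of $\alpha$ satisfies
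$$
\cosh t\le\frac{\sinh(3\ell/2)}{\sinh(\ell/2)}=1+2\cosh\ell<\cosh3 .
$$
The nearest point projection maps this loop onto the core. Thus every point of the core is within distance $3$ of the loop.

Put $W=\log(m/\ell)-3$. If $W>0$, then by \eqref{dist} the $W$-neighborhood of the core lies in the lift of $\An$, and so it embeds in $X$. By \eqref{m},
$$
\cosh W\ge\frac m{2e^3\ell}\ge\frac{|\chi|}{100\,\ell},
$$
and Lemma \ref{collar} gives the required bound. If $W\le0$, then $|\chi|\le2e^3\ell<100\ell$, and the bound is trivial.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Ahl38} L. V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. 43 (1938), 359--364.

\bibitem{BD96} D. E. Barrett and J. Diller, \emph{Contraction properties of the Poincar\'e series operator}, Michigan Math. J. 43 (1996), 519--538.

\bibitem{BS07} A. I. Bobenko and B. A. Springborn, \emph{A discrete Laplace--Beltrami operator for simplicial surfaces}, Discrete Comput. Geom. 38 (2007), 740--756.

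\bibitem{BZ88} Yu. D. Burago and V. A. Zalgaller, \emph{Geometric Inequalities}, Springer, 1988.

\bibitem{Bus92} P. Buser, \emph{Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, 1992.

\bibitem{CD22} T. Cremaschi and L. Dello Schiavo, \emph{Effective contraction of skinning maps}, Proc. Amer. Math. Soc. Ser. B 9 (2022); arXiv:2111.07472.

\bibitem{Dan10} K. Dankwart, \emph{On the large-scale geometry of flat surfaces}, Ph.D. thesis, Bonn, 2010.

\bibitem{Fia41} F. Fiala, \emph{Le probl\`eme des isop\'erim\`etres sur les surfaces ouvertes \`a courbure positive}, Comment. Math. Helv. 13 (1941), 293--346.

\bibitem{Har64} P. Hartman, \emph{Geodesic parallel coordinates in the large}, Amer. J. Math. 86 (1964), 705--727.

\bibitem{Kra72} I. Kra, \emph{Automorphic Forms and Kleinian Groups}, Benjamin, 1972.

\bibitem{MS91} H. Masur and J. Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991), 455--543.

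\bibitem{McM89} C. McMullen, \emph{Amenability, Poincar\'e series and quasiconformal maps}, Invent. Math. 97 (1989), 95--127.

\bibitem{McM90} C. McMullen, \emph{Iteration on Teichm\"uller space}, Invent. Math. 99 (1990), 425--454.

\bibitem{Oht92} H. Ohtake, \emph{On the norm of the Poincar\'e series operator for a universal covering group}, J. Math. Kyoto Univ. 32 (1992), 57--72.

\end{thebibliography}
\end{document}
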